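# Homotopy Classes of Maps Controlled by Area Dilation

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $V$ and $W$ be closed Riemannian manifolds with $m=\dim V\ge 2$. The area dilation $J(f)$ of a map $f:V\to W$ is the product of the two largest singular values of $df$. We prove that if $J(f)$ is small in $L^{m/2}$, then $f$ is homotopic to a map into the one-skeleton of $W$. No assumption is made on curvature or topology, and the exponent is optimal. We also attach a homotopy class to every $W^{1,2}$ map with area dilation in $L^{m/2}$, and show that it survives weak limits unless $J^{m/2}$ concentrates. As an application, the Skyrme energy has a minimizer in every homotopy class of maps from a closed three-manifold to an arbitrary closed manifold. The analytic input is the mean curvature flow of area decreasing graphs, applied to families of two-spheres in $W$.

# 1 Introduction

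A geometric flow that preserves a condition on tangent planes turns that condition into a homotopy. Wang [20] found such a condition for graphs: under suitable curvature hypotheses, the tangent planes of area decreasing maps form a sub-bundle of the Grassmannian bundle that the mean curvature flow preserves. In this article we run the flow only on two-spheres in the target, where the curvature hypotheses can always be arranged, and deduce results for arbitrary manifolds.

Let $V$ and $W$ be closed connected Riemannian manifolds, $m=\dim V\ge2$, and fix a smooth triangulation of $W$. For $f:V\to W$, let $\lambda_1\ge\lambda_2\ge\cdots$ be the singular values of $df$ and put $J(f)=\lambda_1\lambda_2$.

Gromov [7] asked how dilation constrains the homotopy class of a map. Using families of two-spheres, he proved that a map between spheres with uniformly small $J$ is null-homotopic. For unit spheres $J<1$ suffices, by [20] when the target is $S^2$ and by Tsui and Wang [19] in general. Later work [10, 11, 16, 18] extends this to manifolds satisfying curvature inequalities. Differential forms control rational invariants such as the Hopf invariant [7, 15], and a Lipschitz map with $J=0$ on a simply connected manifold factors through a tree [21]. To our knowledge, the problem for general $V$ and $W$ has remained open. We settle it, with an integral bound in place of the uniform one.

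**Theorem A** *There is $\varepsilon=\varepsilon(V,W)>0$ such that every smooth map $f:V\to W$ with $\int_V J(f)^{m/2}<\varepsilon$ is homotopic to a map into the one-skeleton of $W$. In particular, $f$ is null-homotopic if $V$ or $W$ is simply connected, or if $\pi_1(V)$ is finite.*

The conclusion is optimal, since a Lipschitz map into a graph has $J=0$. So is the exponent: concentrating an essential map $S^m\to W$ at a point makes $\int J^q$ tend to zero for every $q<m/2$. The analogue for three-dimensional volumes is false, by Guth's essential maps $S^4\to S^3$ of arbitrarily small $3$-dilation [8].

The same method applies to discontinuous maps. Put
$$\mathcal A=\{u\in W^{1,2}(V,W): J(u)\in L^{m/2}(V)\}.$$

**Theorem B** *One can assign to each $u\in\mathcal A$ a homotopy class $[u]$ of continuous maps $V\to W$ so that:*

*(i) if $u$ is smooth, $[u]$ is its usual class;*

*(ii) if $u_i,u\in\mathcal A$, $u_i\rightharpoonup u$ in $W^{1,2}$, and the functions $J(u_i)^{m/2}$ are equi-integrable, then $[u_i]=[u]$ for all large $i$.*

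Maps in $W^{1,m}$ have homotopy classes [17, 3], but in general a $W^{1,2}$ bound preserves only the class on the one-skeleton [22]. Theorem B says that the $2\times2$ minors carry all the remaining information, torsion included.

**Corollary** *Let $q>m/2$. Then $E(u)=\int_V|du|^2+J(u)^q$ attains its minimum on $\{u\in\mathcal A:[u]=\alpha\}$ for every homotopy class $\alpha$. Only finitely many classes have minimum below a given bound.*

One may replace $J$ by the Hilbert–Schmidt norm of $\Lambda^2du$. For $m=3$ and $q=2$ this gives the Skyrme energy in Manton's form [13]. Homotopy sectors for energies of this type have been constructed for the targets $S^3$ [4], $S^2$ [2], compact Lie groups [1] and certain homogeneous spaces [9], in the last two cases with a Lie bracket in the quartic term. Those constructions use the homogeneous structure of the target.

The proofs have three steps. Moser's argument [14] makes a two-sphere of area less than $4\pi$ pointwise area decreasing, and the flow then contracts such spheres in families, with control of area. It follows that a map on the one-skeleton of a triangulation of $V$, whose triangles bound discs of small area, determines a homotopy class on all of $V$. This is modelled on Lüscher's construction of a bundle from a lattice gauge field with small plaquettes [12]. Finally we restrict $u$ to randomly displaced grids, in the spirit of [5, 22].

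# 2 Analysis of two-spheres of small area

Scale $W$ so that its sectional curvature is at most one, and embed it isometrically in $\mathbb R^N$. Let $\Pi$ be the nearest point projection onto $W$. Areas are counted with multiplicity.

Let $S$ be the round two-sphere of area $A\le4\pi$, curvature $k=4\pi/A\ge1$ and area form $\Omega$. In the Grassmannian bundle of $S\times W$, let $\mathfrak S$ consist of the oriented planes on which $\Omega-\omega$ is positive for every two-covector $\omega$ of comass at most one on $W$. These are the graphs of the linear maps with $\lambda_1\lambda_2<1$. The preservation of $\mathfrak S$ is the idea of [20]. We use it in the following form, due to Lee and Lee [10].

**Theorem 2.1** *Let $u:S\to W$ be smooth with $J(u)<1$. The mean curvature flow of its graph exists for all time and consists of graphs of maps $u_t$ with $J(u_t)<1$. The maps $u_t$ converge smoothly to a constant.*

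Put $\eta=*\Omega=((1+\lambda_1^2)(1+\lambda_2^2))^{-1/2}$. The evolution equation of a parallel form [20, Proposition 3.1] gives, along this flow,
$$\Big(\frac d{dt}-\Delta\Big)\eta\ \ge\ (1-\lambda_1\lambda_2)\,\eta\,|\mathrm{II}|^2+k\,\eta^3(\lambda_1^2+\lambda_2^2-2\lambda_1^2\lambda_2^2)\ \ge\ 0. \tag{2.1}$$
Hence $\min\eta$ is non-decreasing in $t$.

A *family* of smooth maps will mean a continuous map from a compact space $Z$ into $C^\infty$. Let $Q=[0,1]^2$.

**Proposition 2.1** *Let $u_z:Q\to W$ be a family of smooth maps of area less than $A\le4\pi$, with $u_z$ equal to a constant $w_z$ on a fixed neighborhood of $\partial Q$. It can be deformed to the family of constants $w_z$ through maps of area less than $A$ that equal $w_z$ near $\partial Q$.*

*Proof.* Regard $u_z$ as a map on $S$ that is constant near a point $\infty$. Put
$$\rho_z=(J(u_z)^2+\delta^2)^{1/2}+b_z,$$
where the constant $b_z$ makes $\int_S\rho_z=A$. For small $\delta$, all $b_z$ are positive. Moser's construction gives isotopies, continuous in $z$, from the identity to diffeomorphisms $\psi_z$ with $\psi_z^*(\rho_z\Omega)=\Omega$. Composition with these isotopies does not change area, and
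$$J(u_z\circ\psi_z)=(J(u_z)/\rho_z)\circ\psi_z<1 .$$

Now apply Theorem 2.1. The area stays below $A$ because $J<1$, and on finite time intervals the solutions depend continuously on $z$. For each $z$, $\min\eta$ tends to one. By (2.1) and Dini's theorem it does so uniformly in $z$. Thus at one finite time all the maps have very small gradient, and we contract them along geodesics to their values at $\infty$.

We have obtained a free homotopy $u_z^\tau$, $0\le\tau\le1$, which we may take to be smooth in $\tau$. It moves the base point along $\beta_z(\tau)=u_z^\tau(\infty)$. To correct this, choose a small closed disc $D$ about $\infty$ inside the region where the $u_z$ are constant. Choose a smooth $q:S\to S$ that sends $D$ to $\infty$, maps $S\setminus D$ diffeomorphically onto $S\setminus\{\infty\}$, and is the identity outside that region.

Outside $D$, replace $u_z^\tau$ by $u_z^\tau\circ q$. On $D$, use a radial map that runs backwards along $\beta_z|_{[0,\tau]}$ and rests near $\partial D$ and near $\infty$. The new map equals $w_z$ near $\infty$, has the same area as $u_z^\tau$, and is $u_z$ for $\tau=0$. For $\tau=1$ it factors through the path $\beta_z$, along which we retract it with zero area. □

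For a rectifiable loop $\gamma$ in $W$, let $\operatorname{Fill}(\gamma)\in[0,\infty]$ be the infimum of the areas of Lipschitz discs bounded by a parametrization of $\gamma$. For paths $c,c'$ with the same endpoints, put
$$d(c,c')=\operatorname{Fill}(c\cdot\overline{c'}),$$
where the bar denotes reversal. This satisfies the triangle inequality and is subadditive under concatenation. Reparametrization and backtracking do not change it. If two loops are uniformly close, the annulus $\Pi((1-s)\gamma+s\gamma')$ shows that
$$\operatorname{Fill}(\gamma')\le\operatorname{Fill}(\gamma)+C\|\gamma-\gamma'\|_\infty\big(\operatorname{length}\gamma+\operatorname{length}\gamma'\big). \tag{2.2}$$

Call a family of paths $c_z(t)$ *tame* if it is continuous in $(z,t)$ and uniformly Lipschitz in $t$. By (2.2), $d$ is continuous on tame families.

**Proposition 2.2** *Let $Z$ be a compact polyhedron of dimension at most $n$, and let $2n\varepsilon\le4\pi$. Let $c_z,c_z'$ be tame families with common endpoints and $d(c_z,c'_z)<\varepsilon$ for each $z\in Z$. Then there is a tame homotopy $c_z^s$ from $c_z$ to $c'_z$, fixing the endpoints, with $d(c_z^s,c_z')<(2n+1)\varepsilon$.*

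*Proof.* Let $\gamma_z=\overline{c_z'}\cdot c_z$, a loop based at the common endpoint $w_z$. Up to backtracking, $c_z=c_z'\cdot\gamma_z$. It therefore suffices to contract the based loops $\gamma_z$ through loops of filling area less than $(2n+1)\varepsilon$.

Reparametrize $\gamma_z$ to rest near its ends, mollify slightly, and project to $W$. By (2.2) this is a tame deformation through loops with $\operatorname{Fill}<\varepsilon$. So we may assume that the $\gamma_z$ form a family of smooth loops.

By a *filling* of $\gamma_z$ we mean a smooth $H:Q\to W$ with
$$H(0,t)=\gamma_z(t),\qquad H(1,t)=H(s,0)=H(s,1)=w_z,$$
which near each side of $Q$ is independent of the normal variable. We concatenate and reverse such maps in the variable $s$. It is enough to find a family of fillings over $Z$ of area less than $(2n+1)\varepsilon$, since the loops $H_z(s,\cdot)$ then give the contraction.

*Local families.* Each $\gamma_{z_0}$ has a filling $H_0$ of area less than $\varepsilon$. Indeed, a Lipschitz one can be made to rest near $\partial Q$ and then mollified, and area is continuous in $W^{1,2}$. Let $\zeta(s)$ be smooth, equal to $1$ near $0$ and to $0$ near $1$. For $z$ near $z_0$,
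$$H_z=\Pi\big(H_0+\zeta(s)(\gamma_z-\gamma_{z_0})+(1-\zeta(s))(w_z-w_{z_0})\big)$$
is a family of fillings of area less than $\varepsilon$.

Take a fine triangulation of $Z$. In its barycentric subdivision, the open stars of the barycenters of the $j$-simplices are small and pairwise disjoint. Their unions, for $j=0,\dots,n$, cover $Z$. Hence $Z$ is a union of compact sets $Z_0,\dots,Z_n$, each having a neighborhood that carries a family of fillings of area less than $\varepsilon$.

*Gluing.* Suppose $H$ is a family of area less than $(2j-1)\varepsilon$ over a compact neighborhood $O$ of $Z_0\cup\dots\cup Z_{j-1}$. Let $H'$ be a family of area less than $\varepsilon$ over a compact neighborhood $O'$ of $Z_j$. Over $O\cap O'$, deform
$$H\ \simeq\ H'\cdot\big(\overline{H'}\cdot H\big)\ \simeq\ H' .$$
The first deformation inserts a backtrack. The second is Proposition 2.1, applied to the spheres $\overline{H'}\cdot H$ of area less than $2j\varepsilon\le4\pi$. We get a homotopy $G^\tau$ from $H$ to $H'$ through fillings of area less than $(2j+1)\varepsilon$.

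Choose a continuous $\chi:Z\to[0,1]$ that is $0$ near $(Z_0\cup\dots\cup Z_{j-1})\setminus\operatorname{int}O'$ and $1$ near $Z_j\setminus\operatorname{int}O$. These two compact sets are disjoint. Then $G_z^{\chi(z)}$, continued by $H$ and $H'$, is a family of fillings over a neighborhood of $Z_0\cup\dots\cup Z_j$. Induction on $j$ finishes the proof. □

# 3 Extension of maps from the one-skeleton

Let $X$ be a finite simplicial complex with ordered vertices, and put $a_k=6^kk!$. If $g$ is defined on a simplex containing $x$ and $y$, write $g[x,y]$ for the path $t\mapsto g((1-t)x+ty)$.

**Definition 3.1** *A continuous map $g$ from a subcomplex of $X$ to $W$ is $\varepsilon$-thin if the following hold on each simplex $\sigma=[v_0,\dots,v_k]$, $v_0<\dots<v_k$, of its domain. The paths $g[x,v_k]$, $x\in\sigma$, form a tame family, and if $k\ge2$,*
$$d\big(g[p,v_k],\ g[p,v_{k-1}]\cdot g[v_{k-1},v_k]\big)<a_k\varepsilon\qquad\text{for all }p\in[v_0,\dots,v_{k-1}]. \tag{3.1}$$

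For example, a Lipschitz map is $\varepsilon$-thin if it has area less than $\varepsilon$ on every straight triangle contained in a simplex.

**Proposition 3.1** *Let $\dim X\le n$ and $a_n\varepsilon\le1$, and let $Y$ be a subcomplex. Suppose $g:Y\cup X^{(1)}\to W$ is Lipschitz on edges and $\varepsilon$-thin on $Y$, and that $\operatorname{Fill}(g|_{\partial\sigma})<\varepsilon$ for every two-simplex $\sigma$ not in $Y$. Then $g$ extends to an $\varepsilon$-thin map on $X$.*

*Proof.* We extend over the simplices in order of dimension. Let $\sigma=[v_0,\dots,v_k]$, $k\ge2$, be a simplex not in $Y$, and suppose $g$ is already $\varepsilon$-thin on $\partial\sigma$. Put $\sigma'=[v_0,\dots,v_{k-1}]$. We have two tame families,
$$\rho_p=g[p,v_{k-1}]\cdot g[v_{k-1},v_k]\quad(p\in\sigma'),\qquad c_p=g[p,v_k]\quad(p\in\partial\sigma').$$
We claim that
$$d(c_p,\rho_p)<3a_{k-1}\varepsilon\qquad\text{for }p\in\partial\sigma'. \tag{3.2}$$

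For $k=2$ this follows from the hypothesis on $\partial\sigma$. Let $k\ge3$. If $p$ lies in a facet of $\sigma'$ containing $v_{k-1}$, apply (3.1) to the simplex spanned by that facet and $v_k$. Otherwise $p\in[v_0,\dots,v_{k-2}]$, and we compare successively
$$g[p,v_k],\qquad g[p,v_{k-2}]\cdot g[v_{k-2},v_k],\qquad g[p,v_{k-2}]\cdot g[v_{k-2},v_{k-1}]\cdot g[v_{k-1},v_k],\qquad\rho_p .$$
By (3.1) for $[v_0,\dots,v_{k-2},v_k]$, for $[v_{k-2},v_{k-1},v_k]$ and for $\sigma'$, consecutive paths are at distance less than $a_{k-1}\varepsilon$. This proves (3.2).

Let $Z$ be a narrow closed collar of $\partial\sigma'$ in $\sigma'$, with retraction $p\mapsto\hat p$ onto $\partial\sigma'$. Extend the family $c$ to $Z$ by
$$c_p=\Pi(c_{\hat p}+\rho_p-\rho_{\hat p}).$$
This is a tame family of paths from $g(p)$ to $g(v_k)$. By (2.2), it satisfies (3.2) if the collar is narrow enough.

Since $2(k-1)\cdot3a_{k-1}\varepsilon\le a_k\varepsilon\le1$, Proposition 2.2 applies on $Z$. It gives a tame homotopy $c_p^s$ from $c_p$ to $\rho_p$ with
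$$d(c_p^s,\rho_p)<3(2k-1)a_{k-1}\varepsilon\le a_k\varepsilon .$$
Let $s(p)$ increase from $0$ on $\partial\sigma'$ to $1$ on the inner boundary of $Z$. Define
$$g((1-t)p+tv_k)=\begin{cases}c_p^{s(p)}(t),&p\in Z,\\ \rho_p(t),&p\in\sigma'\setminus Z.\end{cases}$$
This is continuous, agrees with $g$ on $\partial\sigma$, and satisfies (3.1). Every path $g[x,v_k]$ is a final segment of one of these paths, so these form a tame family too. □

From now on $\varepsilon_0=1/a_{m+1}$. A *skeleton map* on a complex assigns points of $W$ to its vertices and rectifiable paths joining them to its edges. It is *$\varepsilon$-small* if the boundary of every two-simplex has $\operatorname{Fill}<\varepsilon$.

Let $K$ triangulate $V$ and let $g$ be an $\varepsilon_0$-small skeleton map on $K$. Order the vertices and parametrize the edges by Lipschitz maps. By Proposition 3.1, $g$ has an $\varepsilon_0$-thin extension $V\to W$. We denote its homotopy class by $[g]$.

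**Proposition 3.2** *The class $[g]$ does not depend on these choices. Moreover:*

*(a) The restrictions of an $\varepsilon_0$-small skeleton map on a triangulation of $V\times[0,1]$ to the two ends have the same class.*

*(b) For each $L$ there is $\delta>0$ with the following property. If $g_0,g_1$ are $\varepsilon_0/2$-small skeleton maps on $K$, with edges of length at most $L$ and $\|g_0-g_1\|_\infty<\delta$, then $[g_0]=[g_1]$.*

*Proof.* In the situation of (a), take any $\varepsilon_0$-thin extensions on the two ends, and order all the vertices compatibly with the orders on the ends. Proposition 3.1, with $Y=V\times\{0,1\}$, gives a homotopy between the two extensions.

Now triangulate $K\times[0,1]$ in the standard way, without new vertices, and put $g_0$ and $g_1$ on the ends. Send the vertical edge over $v$ to the short geodesic $\gamma_v$ from $g_0(v)$ to $g_1(v)$. Send a diagonal from $(v,0)$ to $(w,1)$ to $g_0[v,w]\cdot\gamma_w$.

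Up to backtracking and an error of $C\delta(L+\delta)$ in filling area, the boundary of each triangle is either trivial or the boundary of a triangle of $g_0$. So the skeleton map is $\varepsilon_0$-small when $\delta$ is small, which gives (b). If $g_0$ and $g_1$ are the same $\varepsilon_0$-small skeleton map up to parametrization, there is no error. This gives the independence of choices, and hence (a). □

We also need a version of the Federer–Fleming deformation [5] that controls the intermediate maps.

**Proposition 3.3** *There are $\theta_W,C_W>0$ such that every Lipschitz map of area $\theta\le\theta_W$ from a finite two-complex to $W$ is Lipschitz homotopic to a map into $W^{(1)}$, through maps of area at most $C_W\theta$.*

*Proof.* Up to a bi-Lipschitz change of metric, the simplices of $W$ are Euclidean. Suppose the image lies in $W^{(k)}$ with $k\ge2$, and let $\mu$ be the push-forward of the area measure of the map.

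In each $k$-simplex $\tau$ we choose a point $p$, not in the image, in the concentric simplex $\tau'$ of half the size. Let $R$ be radial projection from $p$ to $\partial\tau$, and deform by $x\mapsto(1-s)x+sR(x)$. For every $s$ this multiplies areas at $x$ by at most $C|x-p|^{-e}$, where $e=2$ if $k\ge3$. If $k=2$ we may take $e=1$, since the radial direction is not expanded.

As $e<k$, the average of $\int_\tau|x-p|^{-e}d\mu(x)$ over $p\in\tau'$ is at most $C\mu(\tau)$. For small $\theta$ the image covers at most half of $\tau'$. So we can choose $p$ off the image with this integral at most $C\mu(\tau)$. The map is thereby deformed into $W^{(k-1)}$, and its area grows by a bounded factor. Repeat for $k=\dim W,\dots,2$. □

# 4 Proof of Theorems

We begin with the definition of $[u]$ for $u\in\mathcal A$.

**Lemma 4.1** *If $w\in W^{1,2}(\Delta,W)$ on a triangle $\Delta$ has trace in $W^{1,2}(\partial\Delta)$, then $\operatorname{Fill}(w|_{\partial\Delta})\le\operatorname{Area}(w)$.*

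*Proof.* Identify $\Delta$ with the unit disc by a bi-Lipschitz map. Extend $w$ to the disc of radius $3$, constant along rays. The extension is in $W^{1,2}$ and has the same area.

As in [17], the Poincaré inequality shows that the mollifications of $w$ are uniformly close to $W$ on the disc of radius $2$. Their projections to $W$ converge to $w$ in $W^{1,2}$, so their areas converge. On the circle of radius $2$ they converge uniformly, with bounded length, to the given loop. Now apply (2.2). □

Embed $V$ in $\mathbb R^\ell$, let $P$ be the nearest point projection onto $V$, and put $U=u\circ P$. Fix a smooth triangulation of $V$ and let $K_j$ be its $j$-th iterated Freudenthal subdivision [6]. Each $m$-simplex of $K_j$ is divided into $2^m$ simplices of $K_{j+1}$, and has diameter at most $C2^{-j}$ and volume at least $c2^{-jm}$.

Let $X_j$ be the triangulation of $V\times[0,1]$ with $K_j$ at the bottom and $K_{j+1}$ at the top, obtained by coning off the cells $\sigma\times[0,1]$, $\sigma\in K_j$, from their centers in order of dimension.

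Send each vertex $(x,s)$ of $X_j$ independently to a uniformly distributed point of the ball in $\mathbb R^\ell$ with center $x$ and radius $2^{-j}$, or radius $2^{-j-1}$ if $s=1$. Extend affinely over the simplices to get $\varphi:X_j\to\mathbb R^\ell$. For $j\ge j_1(V)$ the image lies in the domain of $P$. The restrictions of $\varphi$ to the two ends are independent. We call them the *random grids* of levels $j$ and $j+1$.

Let $y$ lie in an edge or triangle $\tau$ of $X_j$. One of its barycentric coordinates is at least $1/3$, so $\varphi(y)$ has probability density at most $C2^{j\ell}$. Hence, for $F\ge0$ on $V$,
$$\mathbb E\,F(P\varphi(y))\le C2^{jm}\int_{B_\tau}F. \tag{4.1}$$
Here the $B_\tau$ are balls in $V$ of radius $C2^{-j}$, whose overlap is bounded independently of $j$.

Apply (4.1) to a rapidly convergent sequence of smooth $\mathbb R^N$-valued approximations of $u$. It follows that, almost surely, $U\circ\varphi$ is in $W^{1,2}$ on every edge and triangle, takes values in $W$, obeys the chain rule, and has compatible traces. In particular it defines a skeleton map.

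The area of $U\circ\varphi$ on a triangle $\tau$ is at most $C_14^{-j}$ times the mean of $J(u)\circ P\varphi$ over $\tau$. Given $\varepsilon>0$, put $M=\varepsilon4^j/(2C_1)$ and $J'=J(u)1_{\{J(u)>M\}}$. If the area is at least $\varepsilon$, then the mean of $J'\circ P\varphi$ is at least $M$. By the inequalities of Markov and Jensen and by (4.1), this has probability at most
$$CM^{-m/2}2^{jm}\int_{B_\tau}(J')^{m/2}.$$
The powers of $2^j$ cancel. Summing over $\tau$,
$$\operatorname{Prob}\{\text{some triangle of }X_j\text{ has area}\ge\varepsilon\}\ \le\ C\varepsilon^{-m/2}\int_{\{J(u)>c\varepsilon4^j\}}J(u)^{m/2}, \tag{4.2}$$
where $c$ and $C$ depend only on $V$.

Call a grid *good* if all its triangles have area less than $\varepsilon_0/2$. By Lemma 4.1 and Proposition 3.2, a good grid of level $j$ determines a homotopy class $\alpha_j$. It depends measurably on the grid, by Proposition 3.2(b).

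Take $\varepsilon=\varepsilon_0/2$ in (4.2). Since $u\in\mathcal A$, the right side is at most $1/10$ for all $j\ge j_0$, for some $j_0\ge j_1$. For such $j$, Proposition 3.2(a) shows that $\alpha_j$ and $\alpha_{j+1}$ are defined and equal with probability at least $9/10$. By independence,
$$\sum_\alpha\operatorname{Prob}(\alpha_j=\alpha)\operatorname{Prob}(\alpha_{j+1}=\alpha)\ge\frac9{10}.$$
So some class $\alpha$ has $\operatorname{Prob}(\alpha_j=\alpha)\ge9/10$, and then $\operatorname{Prob}(\alpha_{j+1}=\alpha)\ge8/10$. This class is therefore the same for all $j\ge j_0$. We define $[u]$ to be this class. Thus
$$\operatorname{Prob}(\alpha_j=[u])\ge\frac9{10}\qquad\text{for all }j\ge j_0. \tag{4.3}$$

**Theorem B** *The class $[u]$ is the usual one for smooth maps. If $u_i\rightharpoonup u$ in $W^{1,2}$, with $u_i,u\in\mathcal A$ and $J(u_i)^{m/2}$ equi-integrable, then $[u_i]=[u]$ for large $i$.*

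*Proof.* Let $u$ be smooth and $j$ large. For every grid $\varphi$ of level $j$, the map $U\circ\varphi:V\to W$ is Lipschitz and has area $O(4^{-j})$ on each straight triangle in a simplex. So it is an $\varepsilon_0$-thin extension of its own skeleton map. It is homotopic to $u$, because $P\circ\varphi$ is uniformly close to the identity. This proves (i).

For (ii), equi-integrability and (4.2) allow us to choose one $j_0$ for $u$ and all the $u_i$. Fix $j=j_0$, and use the same random grid for $u$ and $u_i$.

We have $u_i\to u$ in $L^2$, with bounded gradients. By (4.1) and Markov's inequality there are $L<\infty$ and $\delta_i\to0$ such that, with probability at least $9/10$, on every edge
$$\|(U_i\circ\varphi)'\|_{L^2}+\|(U\circ\varphi)'\|_{L^2}\le L,\qquad\|U_i\circ\varphi-U\circ\varphi\|_{L^2}\le\delta_i .$$
Here edges are parametrized by $[0,1]$. On this event the edge lengths are at most $L$, and
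$$\|U_i\circ\varphi-U\circ\varphi\|_\infty^2\le\delta_i^2+2L\delta_i .$$
By (4.3), with probability at least $7/10$ these bounds hold, the grid is good for both maps, and the two skeleton maps have classes $[u_i]$ and $[u]$. For large $i$, Proposition 3.2(b) gives $[u_i]=[u]$. □

We prove Theorem A for all maps in $\mathcal A$.

**Theorem A** *There is $\varepsilon(V,W)>0$ such that, if $u\in\mathcal A$ and $\int_VJ(u)^{m/2}<\varepsilon(V,W)$, then $[u]$ contains a map into $W^{(1)}$. This map is null-homotopic in $W$ if $V$ or $W$ is simply connected, or if $\pi_1(V)$ is finite.*

*Proof.* Let $K=K_{j_1}$ have $T$ triangles. Choose $\varepsilon_1\le\varepsilon_0/2$ with $T\varepsilon_1\le\theta_W$ and $C_WT\varepsilon_1<\varepsilon_0/2$. If $\int J(u)^{m/2}$ is small enough, the right side of (4.2) with $\varepsilon=\varepsilon_1$ is at most $1/10$ for every $j\ge j_1$. So we may take $j_0=j_1$. By (4.3) and Lemma 4.1, some grid of level $j_1$ gives an $\varepsilon_1$-small skeleton map $g$ on $K$ with $[g]=[u]$.

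Extend $g$ to a Lipschitz map $g_0:K^{(2)}\to W$ of area less than $T\varepsilon_1$. Proposition 3.3 gives a Lipschitz homotopy $g_s$, through maps of area less than $\varepsilon_0/2$, to a map $g_1:K^{(2)}\to W^{(1)}$. The restrictions of the $g_s$ to $K^{(1)}$ are $\varepsilon_0/2$-small skeleton maps. Applying Proposition 3.2(b) in small steps, we see that they all have class $[u]$.

A graph is aspherical, so $g_1$ extends to a map $h:V\to W^{(1)}$. We may take $h$ Lipschitz, since a finite graph is a Lipschitz neighborhood retract. Then $h$ has zero area on every triangle, so it is an $\varepsilon_0$-thin extension of $g_1|_{K^{(1)}}$. Hence $h\in[u]$.

If $W$ is simply connected, the inclusion of $W^{(1)}$ is null-homotopic. If $\pi_1(V)$ is finite, it maps trivially to the free group $\pi_1(W^{(1)})$, and $h$ lifts to a tree. In either case $h$ is null-homotopic. □

**Corollary** *For $q>m/2$, the energy $E(u)=\int_V|du|^2+J(u)^q$ has a minimizer in each class, and only finitely many classes meet a given sublevel set of $E$.*

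*Proof.* Let $E(u_i)$ be bounded. A subsequence converges weakly in $W^{1,2}$ and strongly in $L^2$ to some $u\in W^{1,2}(V,W)$. Since
$$du_i^a\wedge du_i^b=d(u_i^a\,du_i^b),$$
the $2\times2$ minors converge as distributions. They are bounded in $L^q$ with $q>1$, so they converge weakly in $L^q$.

The function $J$ is the operator norm of $\Lambda^2du$, hence convex in the minors. Therefore $u\in\mathcal A$ and $E(u)\le\liminf E(u_i)$. As $q>m/2$, the functions $J(u_i)^{m/2}$ are equi-integrable, and Theorem B gives $[u_i]=[u]$ for large $i$.

Every class contains smooth maps, and applying this to a minimizing sequence produces a minimizer. The same argument rules out a sequence of bounded energy in pairwise distinct classes. □
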